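# Exponential separations for Res(k) and bounded-depth Frege on 3-CNFs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all 1 ≤ k ≤ n we construct a 3-CNF of size poly(n) that has a Res(k+1) refutation of size poly(n) but no Res(k) refutation of size 2ⁿ. Exponential separations were previously known only for k at most logarithmic in the formula size. We prove the same statement at every constant depth. In particular, 3-CNFs exponentially separate depth-d from depth-(d+1) Frege for every d. The proof is a lifting theorem based on a new form of relativization.

## 1. Results

### Proof systems

We use the standard cedent calculus PK. Formulas are built from literals by ⋀ and ⋁ of unbounded fan-in, and negation is defined by De Morgan's laws. A *cedent* is a finite set of formulas, read as a disjunction. A refutation of a CNF derives the empty cedent from its clauses and the axioms {x, ¬x}. It uses weakening and three rules:

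- from Γ, φ infer Γ, ⋁Φ, where φ ∈ Φ;
- from Γ, φ for all φ ∈ Φ infer Γ, ⋀Φ;
- from Γ, φ and Γ, ¬φ infer Γ (cut).

Refutations are dag-like. The size |π| of a refutation π is its number of symbols.

Let 𝓕₀(k) consist of the literals and the conjunctions and disjunctions of at most k literals. Let 𝓕_{d+1}(k) consist of 𝓕_d(k) and all conjunctions and disjunctions of its members. The system **PK_d(k)** allows only formulas from 𝓕_d(k). The system **PK_d** allows only formulas of depth at most d, where literals have depth 0. Thus

PK_d ⊆ PK_d(k) ⊆ PK_d(k+1) ⊆ PK_{d+1}.

PK₀ is resolution, and PK₀(k) is Res(k), up to a polynomial change in size. (If Res(k) is defined without the axioms x ∨ ¬x, add these clauses to our formulas.) Allowing k to be logarithmic in the proof size gives PK_{d+1/2}, which for d = 0 is Res(log).

### Previous results

Segerlind, Buss and Impagliazzo [15] exponentially separated Res(k) from Res(k+1) for constant k. Dantchev and Martin [4] obtained such a separation, with lower bound exp(Ω(n^{ε_k})), from the k-fold relativized least number principle. To my knowledge, the largest known range is k ≤ ε log n, due to Segerlind [14]. Pang's recent improved Res(k) lower bounds [11] also concern k ≤ ε log n.

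Krajíček [9] separated depth d from depth d+1 using formulas whose depth grows with d; see also [1]. For CNFs, the best separation was superpolynomial but only quasipolynomial, due to Impagliazzo and Krajíček [7]. An exponential separation is listed as open in [3]. Its first case asks for narrow CNFs that are easy for bounded-depth Frege and hard for Res(log). This is the propositional form of a long-standing problem in bounded arithmetic [8].

### New results

**Theorem 1.** For every d ≥ 0 there is a constant c with the following property. For all n ≥ 2 and 1 ≤ k ≤ n, one can construct in time n^c a 3-CNF that

1. has a PK_d(k+1) refutation of size at most n^c, and
2. has no PK_d(k) refutation of size at most 2ⁿ.

For d = 0, this extends the separation of Res(k) from Res(k+1) to k as large as a fixed power of the formula size. That range is optimal up to the power, since a term never needs more literals than there are variables.

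For k = n, it gives 3-CNFs with polynomial-size PK_{d+1} refutations that require exponential size in PK_d, and even in PK_{d+1/2}. This answers the depth question above.

The constant c is large and is not optimized. Theorem 1 follows by applying the next theorem d+1 times to the least number principle.

**Theorem 2 (lifting).** Let F be a 3-CNF in N variables, let k ≥ 1, and put M = max(N, k, M₀), where M₀ is an absolute constant. One can construct in time M^{O(1)} a 3-CNF L_k(F) with the following properties.

- **(a)** A PK_d refutation π of F yields a PK_d(k+1) refutation of L_k(F) of size (M|π|)^{O(1)}.
- **(b)** A PK₀(k) refutation π of L_k(F) yields a resolution refutation of F of width O(k + log_M |π|).
- **(c)** For d ≥ 1, a PK_d(k) refutation π of L_k(F) yields a PK_{d−1}(q) refutation of F of size at most 2^q, where q = O(k + log |π|).

### Ideas and their sources

As in [4, 5], a node is called active when k designated bits are all true. We store each variable of F at the end of a long path of active nodes. A term with k+1 literals can certify activity and read the value. A term with k literals cannot do both, and it is too short to follow the path. The gadget resembles coloured polynomial local search [10], and long hidden paths also occur in [12].

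The resulting clauses are wide. Splitting them with ordinary extension variables would give short certificates of activity. We therefore hide each extension variable at a random position in a large block before splitting.

The switching lemma follows the method of Håstad and Razborov [6, 13], with subcubes replaced by more general sets of assignments. The passage from decision trees to proofs follows [15] for (b) and [9] for (c).

## 2. The formula L_k(F)

Let F have variables x₁, …, x_N. We may assume it has no empty or tautological clause. Take M₀ ≥ 100 sufficiently large, and put

w = 4k, h = M⁶, ℓ = 2h, m = M¹⁶.

### Step 1: relativization

For each j ∈ [N], *gadget j* has layers 0, …, ℓ. Layer 0 is a single root, and every other layer has m nodes. A node u owns the following variables:

- activity bits R_{u,1}, …, R_{u,k};
- pointers S_{u,v} to all nodes v of the next layer, if u is not in layer ℓ;
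- a value X_u, if u is in layer ℓ.

Put A_u = ⋀_p R_{u,p}. Inside a clause, ¬A_u abbreviates its k negative literals. The CNF G has the following clauses.

- **(G1)** R_{u,p}, for each root u and each p.
- **(G2)** ⋁_v S_{u,v}, for each u not in layer ℓ.
- **(G3)** ¬A_u ∨ ¬S_{u,v} ∨ R_{v,p}, for each pointer S_{u,v} and each p.
- **(G4)** ¬X_u ∨ X_v ∨ ¬A_u ∨ ¬A_v, for distinct u, v in layer ℓ of the same gadget.
- **(G5)** C[X_{u_j}/x_j] ∨ ⋁_j ¬A_{u_j}, for each clause C of F. Here j ranges over the variables of C, and each u_j is any node in layer ℓ of gadget j.

### Step 2: hidden extension variables

Write each clause W of G as guard(W) ∨ λ₁ ∨ … ∨ λ_L. The *guard* consists of its X-literals, of which there are at most three. The *body* λ₁, …, λ_L consists of the other literals and is nonempty.

The pairs (W,i), for 1 ≤ i ≤ L, are called *tokens*. Let B be the total number of tokens and put K = M⁴B. For each token b introduce variables E_{b,1}, …, E_{b,K}. Replace W by the following clauses.

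- **(N1)** guard(W) ∨ E_{(W,1),1} ∨ … ∨ E_{(W,1),K}.
- **(N2)** ¬E_{(W,i),a} ∨ λ_i ∨ E_{(W,i+1),1} ∨ … ∨ E_{(W,i+1),K}, for i < L and a ∈ [K].
- **(N3)** ¬E_{(W,L),a} ∨ λ_L, for a ∈ [K].

In (N1) and (N2), the literals before the last K form the *short part*.

### Step 3: splitting

Let Q = μ₁ ∨ … ∨ μ_p be a clause (N1) or (N2), in the displayed order. Using fresh variables H_{Q,i}, replace it by

μ₁ ∨ H_{Q,1},  ¬H_{Q,i−1} ∨ μ_i ∨ H_{Q,i} (1 < i < p),  ¬H_{Q,p−1} ∨ μ_p.

The result is the 3-CNF L_k(F). It has size M^{O(1)}.

## 3. Analysis of one gadget

A term over the variables of one gadget is *admissible* if it has at most w literals and, for each node u, does not contain all k literals of A_u.

### Inactive states

We need a standard cover-free family 𝒮 of nonempty subsets of [m]. Its defining property is that for every v, and every set Y of at most w other elements, some member of 𝒮 contains v and avoids Y.

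A random set of density 1/(w+1) works for a given pair (v,Y) with probability at least 1/(e(w+1)). It suffices to consider |Y| = w, which gives at most m^{w+1} pairs. By the union bound, ⌈3(w+1)² ln m⌉ sets suffice. Fix such a family.

An *inactive state* of a node u is an assignment to its variables in which exactly one activity bit is 0 and, unless u is in layer ℓ, the set {v : S_{u,v} = 1} belongs to 𝒮. In layer ℓ the value X_u is arbitrary. Each node has O(k³ log M) inactive states, which is at most M⁴.

**Lemma 3.** Let T be admissible. Suppose its literals owned by u are satisfied by an assignment with all activity bits true and at most one pointer true. Then they are satisfied by an inactive state of u.

*Proof.* T has no negative activity literal at u, and it omits some R_{u,p}. Set that bit to 0. Among the pointers of u, T requires at most one to be true and at most w others to be false. Some member of 𝒮 meets these requirements. In layer ℓ, keep X_u unchanged. ∎

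### Seeds and clouds

A *seed* consists of the following independent uniform choices:

- a number t ∈ {0, …, h−1};
- a node v_i in each layer i, forming the *path* v₀, …, v_ℓ;
- an inactive state g_u for every node u.

A *configuration of length r* is an assignment to the gadget such that:

- v₀, …, v_r have all activity bits true;
- for i < r, the only true pointer of v_i is the one to v_{i+1};
- v_r has no true pointer if r < ℓ, and has an arbitrary value if r = ℓ;
- the nodes v_i with i > r have arbitrary inactive states;
- every node u off the path has state g_u.

The *cloud* 𝒞 of the seed is the set of all configurations of length at least t. It contains exactly two configurations of length ℓ. Call them ω⁰ and ω¹, according to the value of v_ℓ. Both satisfy (G1)–(G4). The shorter configurations violate (G2) and are used only for counting.

A term is *open* if it is true at some point of 𝒞 and false at another.

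**Lemma 4.** There is a nonnegative weight function ν on assignments to the gadget, of total weight at most M⁻⁴, with the following property. For each admissible T one can choose, for every seed making T open, a point f(T, seed) ∈ 𝒞 satisfying T, so that for every assignment ω,

Pr[T is open and f(T, seed) = ω] ≤ ν(ω).

*Proof.* Let U be the set of nodes occurring as subscripts in T, counting both ends of each pointer. Then |U| ≤ 2w. Suppose T is open, and let r be the least length of a point of 𝒞 satisfying T. We claim that

(1) T contains the literal S_{v_i,v_{i+1}} for every i with t ≤ i < r.

Suppose this fails for some i. Take a satisfying configuration of length r and remove the pointer of v_i. Then make v_{i+1}, …, v_r inactive using Lemma 3. This gives a satisfying configuration of length i ≥ t, contradicting minimality.

By (1), r ≤ t + w < ℓ. There are two cases.

*Case A: some v_i with i > r lies in U.* Let f be a satisfying configuration of length r in which every v_i ∉ U with i > r has state g_{v_i}. One exists because T does not mention those nodes.

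To bound the probability, let η_r be the distribution of the length-r configuration in which every inactive node u has state g_u. Fix ω. Its active nodes determine r and v₀, …, v_r.

Suppose Case A holds and f = ω. Then the path begins with these nodes. Moreover, there is a nonempty set U′ ⊆ U, in layers above r, such that the path contains U′ and g_u agrees with ω at every inactive node u ∉ U′.

For fixed U′, these conditions have probability at most η_r(ω)(M⁴/m)^{|U′|}. Indeed, compared with η_r(ω), each node of U′ contributes a factor 1/m for lying on the path, and a factor at most M⁴ because g_u is unconstrained. Summing over U′ gives

Pr[Case A and f = ω] ≤ ((1 + M⁴/m)^{2w} − 1) η_r(ω) ≤ (4wM⁴/m) η_r(ω).

*Case B: no v_i with i > r lies in U.* Configurations of length at least r differ only in the variables of these nodes and in S_{v_r,v_{r+1}}. None of those variables occurs in T. Hence all these configurations satisfy T. Put f = ω⁰.

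Since T is open, r > t. By (1), T contains a pointer leaving layer t. At most w layers have this property, and t is independent of ω⁰. Writing η for the distribution of ω⁰, we get

Pr[Case B and f = ω] ≤ (w/h) η(ω).

So we may take ν = (4wM⁴/m) ∑_{r<ℓ} η_r + (w/h) η. Its total weight is at most 32M⁻⁵ + 4M⁻⁵ ≤ M⁻⁴. ∎

## 4. The switching lemma

### The random substitution

Choose independently a seed for every gadget and a uniform *key* κ_b ∈ [K] for every token b. For x ∈ {0,1}^N, define an assignment σ(x) to the variables of L_k(F) as follows.

- Gadget j receives the configuration ω_j^{x_j}.
- A token (W,i) is *on* if some body literal λ_{i′} of W with i′ ≥ i is true. The variable E_{b,a} is true exactly when b is on and a = κ_b.
- H_{Q,i} is true exactly when the first i literals of Q are false.

The R-, S- and E-variables do not depend on x. Write φ^σ(x) for the value of a formula φ under σ(x).

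Define V(X_u) = {x_j} for u in gadget j. If Q is a clause (N1), let V(H_{Q,i}) be the union of V over the guard of Q. For all other variables, let V be empty. Extend V to formulas and cedents by taking unions. Then φ^σ depends only on V(φ), and each literal contributes at most three variables to V(φ).

Call x *consistent on V* if it satisfies every clause of F whose variables all lie in V.

**Lemma 5.** If C′ is a clause of L_k(F) and x is consistent on V(C′), then σ(x) satisfies C′.

*Proof.* A clause W of G can be false only if it is a clause (G5) arising from a clause C of F that x falsifies. Clauses (N2) and (N3) always hold, and (N1) holds exactly when W does.

When Q is split, all the resulting clauses except the last always hold, and the last holds exactly when Q does. If Q is the clause (N1) arising from C, this last clause contains H_{Q,p−1}, and V(H_{Q,p−1}) is the set of variables of C. ∎

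Next we eliminate the H-variables. The R-, S- and X-literals are called *gadget literals*.

**Lemma 6.** Let T be a term with at most k literals and V(T) ≠ ∅. There is a DNF T* without H-variables, independent of the seeds and keys, with the following properties.

1. Under σ(x), T* implies T. They are equivalent if x is consistent on V(T).
2. Each term of T* that contains E_{(W,i),a} positively also contains a body literal λ_{i′} of W with i′ ≥ i.
3. Each term of T* has at most k negative E-literals and no complementary literals, and its part in each gadget is admissible.

*Proof.* Let Q = μ₁ ∨ … ∨ μ_p end in the block E_{b,1}, …, E_{b,K}. Make these replacements in T.

- Replace ¬H_{Q,i} by μ₁ ∨ … ∨ μ_i.
- If μ_i is in the short part, replace H_{Q,i} by ¬μ₁ ∧ … ∧ ¬μ_i.
- If μ_i = E_{b,a}, replace H_{Q,i} by the conjunction of the negated short part with ⋁_{a′>a} E_{b,a′}.

The first two replacements preserve truth values. The third implies H_{Q,i}, because at most one variable in the block is true. It is equivalent to H_{Q,i} whenever Q holds. By the proof of Lemma 5, Q holds if x is consistent on V(H_{Q,i}).

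Now replace each positive E_{(W,i),a} by ⋁_{i′≥i} (E_{(W,i),a} ∧ λ_{i′}). This preserves truth values under σ(x). Expand into a DNF and discard terms with complementary literals. Properties 1 and 2 follow.

Each literal of T contributes at most four gadget literals and at most one negative E-literal to a resulting term.

It also contributes at most one positive activity literal at any given node u. This is clear for gadget literals. For an E- or H-literal, such a contribution is either a body literal of the associated clause W or the single negated body literal from a short part. No clause W has two positive activity literals, and none has activity literals of both signs at the same node.

Finally, T has a literal with nonempty V. This is an X-literal, or an H-literal from (N1) for a clause (G4) or (G5). It contributes no positive activity literal at all. Hence each resulting term contains at most k−1 literals of each A_u. This proves property 3. ∎

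The last paragraph of this proof is the place where k differs from k+1.

### Decision trees

A decision tree over x₁, …, x_N, with leaves labelled 0 or 1, *represents* a DNF D if both of the following hold.

- **(R1)** For each 1-branch there is a term T of D such that T^σ(x) = 1 for all x extending the branch.
- **(R0)** For each 0-branch and each term T of D, we have T^σ(x) = 0 for all x that extend the branch and are consistent on V(T).

**Lemma 7 (switching).** Let D be a k-DNF in the variables of L_k(F), and let s ≥ 1 be an integer. With probability at least 1 − M^{−s/2}, D is represented by a tree of depth less than s.

*Proof.* Terms with V(T) = ∅ are constant under σ. If one of them is true, a single leaf labelled 1 represents D. Otherwise they may be ignored.

Let D* be the disjunction of the DNFs T* for the other terms, with its terms in a fixed order. For a term T of D*, write T_j for its part in gadget j. For every choice of seeds and keys, we construct a tree that evaluates D* under σ(x).

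**The algorithm.** Maintain a set Z of E-variables known to be true, initially empty. The *current set* of gadget j is its cloud if x_j has not been queried, and {ω_j^{x_j}} otherwise. A term T of D* is *live* if:

- each T_j is true at some point of the current set of gadget j;
- each positive literal E_{b,a} of T has a = κ_b;
- T contains no negation of a variable in Z.

A term that is not live is false for all x extending the answers so far. If no term is live, output 0. Otherwise *select* the first live term T and do the following.

1. If some T_j is false at a point of its current set, query x_j for all such j. These gadgets are unqueried, and T_j is open in each of them. This is a *query step*.
2. Otherwise all gadget literals of T are true for every extension x. By Lemma 6(2), so are its positive E-literals. If its negative E-literals are also true, output 1.
3. Otherwise let ¬E_{b,a} be its first false literal, so that a = κ_b. Add E_{b,a} and all positive E-variables of T to Z. This is a *hit* on b.

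Repeat until there is an output. Each step queries a new variable or enlarges Z, so the algorithm terminates. By Lemma 6(1), its tree represents the disjunction of the terms of D with nonempty V.

**Records.** Record a branch as a string. For each queried variable, write its index, the answer, and a bit saying whether it is the last query of its step. For each hit, write the position of the false literal among the negative E-literals of the selected term. The alphabet has at most 4N + k ≤ 5M symbols.

Fix a record τ with y queried variables and z hits. Let 𝓔 be the event that some branch has record τ. That branch is unique, because τ contains the answers. We prove two bounds on Pr[𝓔].

**First bound: Pr[𝓔] ≤ M^{−4y}.** Let J be the set of gadgets queried in τ. Fix all keys, and all seeds outside J.

On 𝓔, for each j ∈ J put ξ_j = f(T_j, seed_j), where T is the term selected when j is queried. Fix a possible value ξ of this tuple. Let 𝓔_ξ be the event that 𝓔 holds with this value.

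Define a *surrogate run* as follows. It performs the steps listed in τ, each time selecting the first live term. The only change to liveness is that the current set of an unqueried j ∈ J is {ξ_j}. At a query step, it uses the recorded variables and answers. At a hit, it updates Z from the selected term and the recorded position. It aborts if this is impossible.

On 𝓔_ξ, the surrogate and real runs select the same terms. To prove this inductively, suppose they have agreed so far, so that they have the same Z. The surrogate current sets are subsets of the real ones, so no earlier term becomes live. It remains to check that the really selected term T stays live. Let j ∈ J be unqueried. If j is queried at this step, then ξ_j satisfies T_j by definition. Otherwise T_j holds on the whole cloud, and in particular at ξ_j.

With τ and ξ fixed, the term selected by the surrogate at any step depends only on the seeds queried in earlier steps. Expose the seeds of J step by step. When seed_j is exposed, the relevant admissible term T_j is already determined. The event 𝓔_ξ requires that T_j is open and f(T_j, seed_j) = ξ_j. By Lemma 4 and independence,

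Pr[𝓔_ξ] ≤ ∏_{j∈J} ν(ξ_j).

Summing over ξ gives the first bound.

**Second bound: Pr[𝓔] ≤ M^{−4z}.** Fix all seeds. Then τ determines the current sets at every step.

Let b₁, …, b_z be the tokens hit, and let T¹, …, T^z be the terms selected at those hits. The tokens are distinct, because a hit puts E_{b,κ_b} into Z. Fix this list of tokens, in at most B^z ways, and fix the keys of all other tokens. We show that at most one choice of the remaining z keys produces τ with this list.

The term T^i has no positive literal belonging to any of b_i, …, b_z. Such a literal would be E_{b,κ_b}, since T^i is live. For b = b_i it would be complementary to the hit literal. For a later token b it would enter Z and prevent the hit on b.

Suppose T¹, …, T^{i−1} and the keys of b₁, …, b_{i−1} have been determined. Then Z is known at the i-th hit. So we can decide liveness for every term with no positive literal belonging to b_i, …, b_z. The first live such term is T^i. The recorded position then gives the key of b_i.

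Thus all z keys are determined, and Pr[𝓔] ≤ (B/K)^z = M^{−4z}.

**Conclusion.** By the two bounds, a record of length L = y + z occurs with probability at most M^{−2L}. A branch with at least s queries has a record of length at least s. The probability that such a branch exists is therefore at most

∑_{L≥s} (5M)^L M^{−2L} ≤ 2(5/M)^s ≤ M^{−s/2}. ∎

## 5. Proof of Theorem 2

### A translation lemma

The following routine lemma serves for both (a) and (c). Let π refute a CNF F′. Let cl(π) consist of all subformulas of its formulas and their negations. Let 𝒜 ⊆ cl(π) contain the literals of cl(π) and be closed under subformulas and negation.

Suppose each φ ∈ 𝒜 is assigned a set P(φ) of terms with at most q literals. For a set Φ of formulas, write P(Φ) = ⋃_{φ∈Φ} P(φ).

**Lemma 8.** Suppose the following cedents have PK₀(q) derivations of size at most Λ from a CNF F″.

- **(T1)** P(φ), P(¬φ), for φ ∈ 𝒜.
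- **(T2)** ¬α, ¬β, for φ ∈ 𝒜, α ∈ P(φ) and β ∈ P(¬φ).
- **(T3)** P(C), for each clause C of F′ used in π.
- **(T4)** For each φ = ⋁Φ in 𝒜: the cedent P(¬φ), P(Φ), and the cedents P(¬ψ), P(φ) for ψ ∈ Φ.

If every formula of π is built from 𝒜 by at most e levels of connectives, then F″ has a PK_e(q) refutation of size (Λ|π|)^{O(1)}.

*Proof.* Extend P recursively. For φ = ⋁Φ outside 𝒜, put

φ° = ⋁P(Φ), P(φ) = {φ°}, P(¬φ) = {¬φ°}.

These formulas lie in 𝓕_e(q) and have polynomial size. For them, (T1) and (T2) are both the cedent {φ°, ¬φ°}, which has a polynomial-size derivation.

Cutting with (T2) gives a derived rule:

(∗) From Δ, P(φ) obtain Δ, ¬β, for any β ∈ P(¬φ).

Replace every cedent Γ of π by P(Γ). Initial cedents are covered by (T1) and (T3), and weakening is immediate. To simulate a cut on φ, apply (∗) to one premise, and then cut each β out of the other.

An inference introducing a formula of 𝒜 can be replaced by cuts with {¬ψ, φ} or with {¬φ} ∪ Φ, where φ = ⋁Φ. The translations of these cedents are given by (T4).

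Introducing φ = ⋁Φ outside 𝒜 is simulated by ⋁-inferences. Now consider introducing ¬φ. The translated premises are Δ, P(¬ψ) for ψ ∈ Φ. By (∗) we obtain Δ, ¬β for every β ∈ P(Φ). One ⋀-inference gives Δ, ¬φ°.

Each simulation has polynomial size. ∎

### Proof of (a)

First derive G from L_k(F) in resolution. Resolving away the H-variables gives (N1) and (N2). Downward induction on i, starting from (N3), gives

¬E_{(W,i),a} ∨ λ_i ∨ … ∨ λ_L for all a.

Resolving the case i = 1 with (N1) gives W.

Now apply Lemma 8 with 𝒜 the literals, q = k+1 and e = d. With u ranging over layer ℓ of gadget j, put

P(x_j) = {A_u ∧ X_u}_u, P(¬x_j) = {A_u ∧ ¬X_u}_u.

For (T1), derive the cedent {A_u : u in layer i} by induction on i. The base case follows from (G1). From (G3) and the ⋀-rule we get ¬A_u, ¬S_{u,v}, A_v. Cuts with (G2) give ¬A_u together with all A_v of the next layer. Cutting these cedents with the induction hypothesis completes the step. At layer ℓ, cut with the easily derived cedents

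¬A_u, A_u ∧ X_u, A_u ∧ ¬X_u.

Condition (T2) follows from (G4) for distinct nodes, and from an axiom for equal nodes.

For (T3), let C have literals y₁, …, y_r, where r ≤ 3. From (G5) we get ¬β₁, …, ¬β_r for all choices of β_i ∈ P(¬y_i). Cutting with (T1), one coordinate at a time, gives P(C).

Condition (T4) is vacuous. All these derivations have size M^{O(1)}. ∎

### Proof of (b)

Put s = ⌊2 log_M |π|⌋ + 1. Each cedent of π can be read as a k-DNF. By Lemma 7 and the union bound, we can fix σ so that every cedent is represented by a tree of depth less than s. For the empty cedent use a single leaf labelled 0.

We show by induction along π that, for every 0-branch β of a cedent Γ, the clause ¬β has a resolution derivation from F of width at most 2s + 9k. For the last cedent this is the required refutation.

It suffices to extend β by a decision tree, with at most 2s + 9k variables on each full branch, so that every branch falsifies a clause of F or a previously derived clause. Resolving up that tree, with weakening, derives ¬β.

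If Γ is initial, query V(Γ), which has at most nine variables. By Lemma 5 and (R0), the answers falsify a clause of F.

Otherwise let φ be the formula introduced or cut by the inference, and query V(φ). For weakening, query nothing. Stop if a clause of F is falsified. If not, an introduced formula is false under σ, by (R0). So, for every rule, we can choose a premise whose formulas outside Γ are all false under the answers obtained.

Run the tree of that premise. A 0-branch falsifies a previously derived clause. On a 1-branch, (R1) gives a formula ψ of the premise that is true for all extensions. It must belong to Γ. Query V(ψ). By (R0) for Γ, the answers falsify a clause of F.

This case uses at most 2s + 6k variables. ∎

### Proof of (c)

Take s as in (b), and let 𝒜 = cl(π) ∩ 𝓕₁(k). Each disjunction in 𝒜 can be read as a k-DNF, and there are at most |π| of them. Fix σ so that all of them are represented by trees of depth less than s.

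Assign a tree to each φ ∈ 𝒜 as follows.

- If φ ∈ 𝓕₀(k), query all of V(φ) and output φ^σ. This tree also represents φ.
- For any other disjunction, use its representing tree.
- For the negation of such a disjunction, use the same tree with the labels exchanged.

Let P(φ) be the set of 1-branches, written as terms. They have at most max(s, 3k) literals.

We use the following observation. Let Δ be a cedent of terms and clauses. Suppose every branch of some tree of depth r either falsifies a clause of F or satisfies a member of Δ. Then Δ has a derivation from F of size 2^{O(r)}|Δ|^{O(1)}, using only literals and members of Δ. Indeed, at each leaf derive Δ together with the negated literals of the branch, and then cut upwards.

For each condition of Lemma 8 there is such a tree of depth O(s+k).

- For (T1), run the tree of φ.
- For (T2), query a variable on which the two branches α and β disagree.
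- For (T3), query V(C) and apply Lemma 5.
- For P(¬φ), P(Φ), run the tree of φ. A 0-branch satisfies P(¬φ). On a 1-branch, (R1) supplies a true ψ ∈ Φ. Querying V(ψ) then satisfies P(ψ).
- For P(¬ψ), P(φ), query V(ψ) and run the tree of φ. The cedent is satisfied unless ψ^σ is true and the tree outputs 0. In that case (R0) shows that a clause of F is falsified.

All these cedents have size at most |π|·2^{O(s+k)}. Lemma 8, with e = d−1, gives a PK_{d−1}(max(s,3k)) refutation of F of size 2^{O(k + log |π|)}. ∎

## 6. Proof of Theorem 1

We use one external result.

**Theorem (Bonet and Galesi [2]).** The least number principle on r elements has an explicit 3-CNF encoding of size r^{O(1)} that has resolution refutations of size r^{O(1)} but requires resolution width Ω(r).

By Theorem 2(b,c), there is an absolute integer constant γ ≥ 1 with the following property. Suppose k′ ≤ q and L_{k′}(F) has a PK_i(k′) refutation of size at most 2^q. Then:

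- if i = 0, F has a resolution refutation of width at most γq;
- if i ≥ 1, F has a PK_{i−1}(γq) refutation of size at most 2^{γq}.

Fix d, n and k ≤ n. Let F₀ be a Bonet–Galesi formula on O(γ^{d+1}n) elements that requires width greater than γ^{d+1}n. Put k_i = γ^{d−i}n for 0 ≤ i < d, and put k_d = k. Define

F_{i+1} = L_{k_i}(F_i), for 0 ≤ i ≤ d.

Our formula is F_{d+1}. For fixed d, it is a 3-CNF constructible in time polynomial in n.

**Upper bound.** F₀ has a polynomial-size PK₀ refutation. If F_i has a polynomial-size PK_i refutation, Theorem 2(a) gives a polynomial-size PK_i(k_i+1) refutation of F_{i+1}. This is also a PK_{i+1} refutation, so the induction continues. Its last step gives a polynomial-size PK_d(k+1) refutation of F_{d+1}.

**Lower bound.** Suppose F_{d+1} has a PK_d(k) refutation of size at most 2ⁿ. By downward induction on i, each F_{i+1} has a PK_i(k_i) refutation of size at most 2^{γ^{d−i}n}. The case i = 0 gives a resolution refutation of F₀ of width at most γ^{d+1}n. This contradicts the choice of F₀. ∎
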